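\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{proposition}[lemma]{PROPOSITION}
\newtheorem{corollary}[lemma]{COROLLARY}
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{remark}[lemma]{REMARK}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\a}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}

\title{H\"older continuity of harmonic functions\\ for singular jump kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For Markov processes on $\R^d$ with a symmetric jump kernel of order $\a$ depending only measurably on the state, we determine how singular the kernel may be without destroying the Krylov--Safonov estimate. A lower bound by dilates of a measure with Fourier decay $|\xi|^{-\kappa/2}$, $\kappa<d$, suffices if $\kappa\ge d(2-\a)$, and this threshold is sharp. For $d\ge3$ and kernels having a rotation invariant minorant of the same order, scaling invariant H\"older estimates hold for all ellipticity constants if and only if $\a\ge1+1/d$. If the kernel itself is rotation invariant and $d\ge 3$, they hold for every order, without densities and without any comparison between different states.
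\end{abstract}

\section{Harmonic functions for a measurable jump kernel}

H\"older continuity of bounded harmonic functions is known for large classes of jump processes with measurable kernels (see \cite{BL,CS,SS,KM,H}). In all of them the kernel has an absolutely continuous part which is bounded from below. What happens for singular kernels is asked in \cite[Section 1.1]{SS} and \cite[Open question 3.4]{FR}. We shall see that the answer depends on a relation between the order of the process and the dimension of its jumps.

Let $(\nu_x)_{x\in\R^d}$ be a kernel consisting of symmetric measures on $\R^d\setminus\{0\}$, and let
\[
h_x(r):=\int\Bigl(1\wedge\frac{|z|^2}{r^2}\Bigr)\nu_x(dz),\qquad
Lf(x):=\int\Bigl(\frac{f(x+z)+f(x-z)}2-f(x)\Bigr)\nu_x(dz).
\]
We suppose that $0<\inf_xh_x(1)\le\sup_xh_x(1)<\infty$; these two bounds will not enter any estimate. By a \emph{process with kernel} $(\nu_x)$ we mean a conservative Hunt process $(X_t,\P^x)$ on $\R^d$ such that $f(X_t)-\int_0^tLf(X_u)\,du$ is a martingale for every $f\in\mathcal C_b^2(\R^d)$ and every starting point. Uniqueness is not required. The Dynkin formula and the L\'evy system formula then hold (see \cite[II.2.42]{JS}).

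We write $T_F$ for the entry time into $F$, $\tau_U$ for the exit time from $U$, $\omega_x^U$ for the $\P^x$-distribution of $X_{\tau_U}$, $\ve_x$ for the Dirac measure at $x$, and $|F|$ for the Lebesgue measure of $F$. A bounded universally measurable function $u$ on $\R^d$ is \emph{harmonic} on a ball $U$ if $u(x)=\int u\,d\omega_x^V$ whenever $V$ is open and $x\in V\subset\ov V\subset U$. Let $Q(x_0,r)$ be the cube with center $x_0$ and diameter $r/5$. We are interested in the following two properties.
\begin{itemize}
\item[(HC)] There are $C,\beta>0$ such that, if $0<r<1$ and $u$ is bounded and harmonic on $B(x_0,r)$, then
\[
|u(x)-u(x_0)|\le C\|u\|_\infty(|x-x_0|/r)^\beta,\qquad x\in B(x_0,r).
\]
\item[(KS)] There is $C\ge1$ such that, if $0<r\le1$ and $F\subset Q(x_0,r)$ is compact, then
\[
\P^x[T_F<\tau_{B(x_0,r)}]\ge C^{-1}(|F|/r^d)^C,\qquad x\in Q(x_0,r).
\]
\end{itemize}
Property (KS) is the estimate of Krylov and Safonov \cite{KS}, the probabilistic form of the weak Harnack inequality. We shall reach (HC) through the following criterion of Hansen \cite[Theorem 2.3]{H}.

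\begin{theorem}\label{hansen}
Let $U_r:=B(x_0,r)$. Suppose that there are $a,a_0,a_1,\de_0\in(0,1)$ and $C_0\ge1$ such that the following holds for all $0<r<1$.
\begin{itemize}
\item[\rm(J$_1$)] For every universally measurable $A\subset U_r$, at least one of the functions $x\mapsto\omega_x^{U_{ar}}(A)$, $x\mapsto\omega_x^{U_{ar}}(U_r\setminus A)$ has infimum greater than $\de_0$ on $U_{a^2r}$.
\item[\rm(J$_2$)] $\omega_x^{U_{a_1^nr}}(U_r^c)\le C_0a_0^n$ for all $n\ge1$ and $x\in U_{a_1^{n+1}r}$.
\end{itemize}
Then the estimate in {\rm(HC)} holds at $x_0$, with $C,\beta$ depending only on these constants.
\end{theorem}

\section{Main results}

Let $\Lambda\ge1$, $0<\a<2$ and $s\ge0$. Each of the following conditions is required for all $x\in\R^d$, all $0<r\le1$ and all unit vectors $e$.
\begin{itemize}
\item[(E)] $h_x(r)\le\Lambda r^{-2}\int_{|z|\le r}\langle e,z\rangle^2\,\nu_x(dz)$.
\item[(A$_\a$)] $h_x(r)\le\Lambda r^{-\a}$ and $r^{-2}\int_{|z|\le r}\langle e,z\rangle^2\,\nu_x(dz)\ge\Lambda^{-1}r^{-\a}$.
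\item[(S$_s$)] There is a kernel $(\mu_x^r)$ such that $r^{-\a}\mu_x^r\le\nu_x$, $\mu_x^r$ is carried by $\ov B(0,r)$, $\int|z|^2\,d\mu_x^r\ge r^2/\Lambda$, and, for every finite measure $\gamma$ on a ball of radius $r$,
\[
r^d\,\Bigl\|\int\ve_y*\mu_y^r\,\gamma(dy)\Bigr\|_2^2\le\Lambda\iint\Bigl(\frac r{|y-y'|}\Bigr)^s\gamma(dy)\,\gamma(dy').
\]
\end{itemize}
Here $\|m\|_2$ is the $L^2$-norm of the density of $m$, and is infinite if there is no density.

Condition (E) is ellipticity without a prescribed order, and (A$_\a$) implies (E) with $\Lambda^2$. Condition (S$_s$) says that one jump turns a distribution of finite $s$-energy into a square integrable one. As shown in Section \ref{examples}, the usual lower bounds on densities give $s=0$, a minorant with Fourier decay $|\xi|^{-\kappa/2}$ gives $s=d-\kappa$, and rotation invariant minorants give $s=1$ if $d\ge3$.

\begin{theorem}\label{main}
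Let $d\ge2$ and suppose {\rm(A$_\a$)} and {\rm(S$_s$)} with
\[
s\le d(\a-1)^+.
\]
Then {\rm(KS)} and {\rm(HC)} hold, with constants depending only on $d,\a,s,\Lambda$.
\end{theorem}

For isotropic jumps in three or more dimensions, ellipticity alone is enough.

\begin{theorem}\label{iso}
Let $d\ge3$. Suppose {\rm(E)} and that every $\nu_x$ is rotation invariant. Then {\rm(KS)} and {\rm(HC)} hold, with constants depending only on $d$ and $\Lambda$.
\end{theorem}

To state the converse of Theorem \ref{main}, let
\[
\kappa_\a:=d-d(\a-1)^+=d\min\{1,2-\a\}.
\]
Let $\mu$ be a symmetric probability measure whose support $\Sigma$ is a compact subset of $\ov B(0,1)\setminus\{0\}$ not contained in a hyperplane, and let
\begin{equation}\label{nu}
\nu:=\sum\nolimits_{j\ge0}2^{j\a}\mu(2^j\,\cdot).
\end{equation}
Clearly, $\nu$ satisfies (A$_\a$) for some $\Lambda$.

\begin{theorem}\label{counter}
Let $d\ge1$ and $0\le\kappa<\kappa_\a$, and suppose that $\Sigma$ can be covered by $O(t^{-\kappa})$ balls of radius $t$, as $t\to0$. Then there is $\Lambda$ such that the following holds for every $\ve>0$.
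\begin{itemize}
\item[\rm(a)] There are a process satisfying {\rm(A$_\a$)} and $\nu_x\ge\nu$, and a compact $F\subset B(0,1)$, such that $|B(0,1)\setminus F|<\ve$ and $\P^0[T_F<\tau_{B(0,1)}]<\ve$.
\item[\rm(b)] If also $\a<\kappa_\a$, that is, $\a<2d/(d+1)$, there are a process satisfying {\rm(A$_\a$)} and $\nu_x\ge\nu$, a function $0\le u\le1$ which is harmonic on $B(0,1)$, and $y\in B(0,\ve)$ such that $u(0)-u(y)>1-\ve$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{sharp}
{\rm(1)} Let $d\ge2$. Conditions {\rm(A$_\a$)} and {\rm(S$_s$)} imply {\rm(KS)}, with a constant depending only on $d,\a,s,\Lambda$, if and only if $s\le d(\a-1)^+$. For $\a<2d/(d+1)$ the same is true of {\rm(HC)}.

{\rm(2)} Let $d\ge3$, and consider the kernels which satisfy {\rm(A$_\a$)} and dominate a rotation invariant kernel satisfying {\rm(A$_\a$)}. For this class, {\rm(HC)} holds with constants depending only on $d,\a,\Lambda$ if and only if $\a\ge1+1/d$.
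\end{corollary}

For diffusions, (KS) is derived from an $L^p$-bound for the Green measure. For jump processes such a bound is false, even if the kernel is rotation invariant \cite{JX,Fo}. We shall prove instead that a definite part of the Green measure has finite energy, and then look at the position of the process immediately \emph{after} a jump.

\section{Square integrable landing measures imply H\"older continuity}

In this section we assume (E). In Sections 3--5 the letters $c,C$ stand for positive constants depending only on the constants in the hypotheses.

\begin{lemma}\label{exit}
Let $0<r\le1$, $0<\rho\le r/2$ and $\tau:=\tau_{B(x_0,r)}$. Then
\begin{gather}
\sup\nolimits_x\E^x\int_0^\tau h_{X_t}(r)\,dt\le C,\qquad \E^{x_0}\int_0^\tau h_{X_t}(r)\,dt\ge c,\label{time}\\
\omega_x^{B(x_0,\rho)}(B(x_0,r)^c)\le C(\rho/r)^{2/\Lambda},\qquad x\in B(x_0,\rho).\label{far}
\end{gather}
If {\rm(A$_\a$)} holds, then moreover $\P^{x_0}[\tau\le t]\le Ctr^{-\a}$.
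\end{lemma}

\begin{proof}
For $f(y):=-\cos(\langle e,y-x_0\rangle/r)$ and $y\in B(x_0,r)$, condition (E) gives
\[
Lf(y)=-f(y)\int\bigl(1-\cos(\langle e,z\rangle/r)\bigr)\nu_y(dz)\ge c\,h_y(r).
\]
The Dynkin formula yields the first estimate, and in particular $\E^x\tau<\infty$. Next let $f:=\varphi((\cdot-x_0)/r)$, where $0\le\varphi\le1$ is smooth, $\varphi(0)=0$ and $\varphi=1$ outside $B(0,1)$. Then $|Lf(y)|\le Ch_y(r)$, which gives the second estimate and the last assertion.

By (E), $-rh_x'(r)=2r^{-2}\int_{|z|\le r}|z|^2\,d\nu_x\ge(2/\Lambda)h_x(r)$ for almost every $r\le1$. Hence $\nu_y(|z|\ge r/2)\le h_y(r/2)\le(2\rho/r)^{2/\Lambda}h_y(\rho)$. So (\ref{far}) follows from the L\'evy system formula and (\ref{time}).
\end{proof}

\begin{lemma}\label{steer}
For $0<\ve<1/2$ there is $c(\ve)>0$ such that
\[
\P^x[T_{\ov B(y,\ve r)}<\tau_{B(y,r)}]\ge c(\ve)\qquad\mbox{if }0<r\le1\mbox{ and }|x-y|\le r/2.
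\]
\end{lemma}

\begin{proof}
By scaling, let $y=0$ and $r=1$. Let $\psi(x):=(1-|x|^2)_+^q$ with an integer $q\ge4\Lambda/\ve^2$. Fix $\ve\le|x|<1$ and put $t:=1-|x|^2$, $\rho:=t/\sqrt q$. For $|z|\le\rho$, the numbers $w:=|z|^2/t$ and $v:=2\langle x,z\rangle/t$ satisfy $w\le1/q$ and $|v|\le1/2$. By the binomial formula,
\[
\frac{\psi(x+z)+\psi(x-z)}{2t^q}\ge(1-w)^q+\binom q2(1-w)^{q-2}v^2\ge1-qw+\frac{q^2v^2}8.
\]
For $|z|>\rho$ we use $\psi\ge0$. By (E), $t^{-q}L\psi(x)\ge(q\ve^2/(2\Lambda)-2)h_x(\rho)\ge0$. The Dynkin formula gives the claim with $c(\ve)=(3/4)^q$.
\end{proof}

Our hypotheses pass to the \emph{rescaled processes} $r^{-1}(X_{r^\a t}-x_0)$, $x_0\in\R^d$, $0<r\le1$ (if only (E) is assumed, the value of $\a$ is irrelevant). From here to the end of Section \ref{newton}, let $\tau:=\tau_{B(0,1/2)}$. We define the \emph{landing measure} $m$ on $B(0,1)$ by
\[
m(A):=\E^0\!\!\sum_{0<t\le\tau,\ |\Delta X_t|\le1/2}\!\!|\Delta X_t|^21_A(X_t)
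=\E^0\int_0^\tau\!\!\int_{|z|\le1/2}|z|^21_A(X_t+z)\,\nu_{X_t}(dz)\,dt.
\]

\begin{proposition}\label{crit}
Suppose that, for every rescaled process, there is a measure $m'\le m$ with $m'(\R^d)\ge c$ and $\|m'\|_2\le C$. Then {\rm(KS)} and {\rm(HC)} hold.
\end{proposition}

\begin{proof}
1) Let $F\subset B(0,1)$ be compact. In the sum defining $m(F)$, the terms with $t<T_F$ vanish and the term with $t=T_F$ is at most $1/4$. By the strong Markov property and (\ref{time}),
\[
c-C|B(0,1)\setminus F|^{1/2}\le m(F)\le C\,\P^0[T_F\le\tau]\le C\,\P^0[T_F<\tau_{B(0,1)}].
\]
So there is $\eta>0$ such that, for $0<r\le 1$ and compact $F\subset B(x,r)$,
\begin{equation}\label{growth}
\P^x[T_F<\tau_{B(x,r)}]\ge c\qquad\mbox{provided }|B(x,r)\setminus F|\le\eta r^d.
\end{equation}

2) We follow the covering argument of \cite{KS}. Let $x_0=0$, $r=1$, $Q_0:=Q(0,1)$, $u(x):=\P^x[T_F<\tau_{B(0,1)}]$ and $E_t:=Q_0\cap\{u\ge t\}$. By the strong Markov property, $u(x)\ge t\,\P^x[T_K<\tau_V]$ for compact $K\subset\{u\ge t\}$ and open $V\subset B(0,1)$.

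Let $Q$ be a dyadic subcube of $Q_0$, with center $y$ and side $l$, such that $|Q\setminus E_t|\le\eta'|Q|$, where $\eta':=4^{-d-1}\eta$. By (\ref{growth}), $u\ge ct$ on $\ov B(y,l/4)$. Since $B(y,4\sqrt d\,l)\subset B(0,1)$, Lemma \ref{steer} gives $u\ge c_1t$ on $\ov B(y,2\sqrt d\,l)$, with $c_1\in(0,1)$. This ball contains $Q$ and its predecessor. By the Calder\'on--Zygmund lemma \cite[Lemma 4.2]{CC}, for every $t$ either $u\ge c_1t$ on $Q_0$ or $|E_t|\le(1-\eta')|E_{c_1t}|$. Since $F\subset E_1$, iteration yields (KS).

3) By (\ref{far}), (J$_2$) holds, and we may choose $a\le1/(10\sqrt d)$ such that the sum of the two functions in (J$_1$) is at least $1/2$ on $U_{ar}$. One of them is then at least $1/4$ on a compact set filling a third of $Q(x_0,ar)$. By (KS) and the strong Markov property, it is at least $c$ on $Q(x_0,ar)\supset U_{a^2r}$. So (J$_1$) holds, and Theorem \ref{hansen} applies.
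\end{proof}

\section{An energy estimate using convex functions}

Let $d\ge2$, assume (A$_\a$), and define
\[
G(A):=\E^0\int_0^\tau1_A(X_t)\,dt,\qquad G_k(x):=2^{kd}G(B(x,2^{-k})),\qquad p:=\frac d{d-1}.
\]
By (\ref{time}), $c\le G(\R^d)\le C$. We test $G$ with a convex function, as in Krylov's estimate for diffusions \cite[Chapter 2]{Kr}. The use of dyadic rings is close to the nonlocal Aleksandrov estimate in \cite{CS}, and the convex function is obtained by optimal transport, as in \cite{CNV}.

\begin{lemma}\label{abp}
$\sum_{k\ge0}2^{-k(2-\a)p}\int G_k^p\,dx\le C$.
\end{lemma}

\begin{proof}
Given $K\ge2$, $\rho\le1/K$ and $e$, let $A(\rho,e):=\{z\colon|z|\le K\rho,\ \langle e,z\rangle\ge2\rho\}$. By (A$_\a$) and symmetry,
\[
\Lambda^{-1}(K\rho)^{2-\a}\le\Lambda(2\rho)^{2-\a}+2(K\rho)^2\nu_x(A(\rho,e)).
\]
We fix $K=2^{k_0}$ so large that this implies $\nu_x(A(\rho,e))\ge c\rho^{-\a}$.

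Let $w$ be smooth and convex, fix $x$, and let $v(z):=w(x+z)-w(x)-\langle\nabla w(x),z\rangle\ge0$. Let $M$ be the maximum of $v$ on $\ov B(0,2\rho)$, attained at $z_0$. Integrating $\Delta v\ge0$ against a cutoff function, we get $M\ge c\rho^{2-d}\int_{B(x,\rho)}\Delta w$. If $M>0$, then $\nabla v(z_0)\ne0$, and by convexity $v\ge M$ on $A(\rho,e)$, where $e$ is the direction of $\nabla v(z_0)$. The rings $\{2\rho\le|z|\le K\rho\}$, $\rho=2^{-k}$, have bounded overlap. Therefore
\begin{equation}\label{convex}
\int_{|z|\le1}v\,d\nu_x\ge c\sum\nolimits_{k\ge k_0}2^{-k(2-\a)}\,2^{kd}\int_{B(x,2^{-k})}\Delta w.
\end{equation}

Now let $g\ge0$ be continuous with compact support and $\int g^d=1$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{V}, there is a convex function $w_0$ whose gradient maps $g^d\,dx$ to Lebesgue measure on the centered ball of volume $1$, and whose pointwise Hessian has determinant $g^d$ almost everywhere on $\{g>0\}$. We may take $w_0$ finite on $\R^d$ with $|\nabla w_0|\le C$. By the arithmetic-geometric mean inequality, $\Delta w_0\ge g$ as distributions. Mollifying and subtracting a constant, we obtain a smooth convex $w$ with $w(0)=0$, $|\nabla w|\le C$ and $\Delta w\ge g_\ve$, the mollification of $g$.

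Let $\chi$ be a smooth cutoff with $1_{B(0,2)}\le\chi\le1_{B(0,3)}$. Then $|\chi w|\le C$, and for $|x|<1/2$ the left side of (\ref{convex}) is at most $L(\chi w)(x)+C$. The Dynkin formula and $\ve\to0$ give
\[
\int g\sum\nolimits_{k\ge k_0}2^{-k(2-\a)}G_k\,dx\le C.
\]
By duality, the sum has $L^p$-norm at most $C$. Its terms are positive, and the terms with $k<k_0$ are bounded with bounded support. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U(x):=\int|x-y|^{-s}\,G(dy)$. We claim that
\begin{equation}\label{pot}
\int U^{p-1}\,dG\le C.
\end{equation}
This is trivial for $s=0$, so let $0<s\le d(\a-1)$. If $|x-y|<2^{-k-1}$, then $G_{k+1}(x)\le2^dG_k(y)$. Averaging over $y$ and integrating with respect to $G(dx)$, we see that $\int G_{k+1}^{p-1}\,dG\le C\int G_k^p\,dy$. Further,
\[
U\le C+C\sum\nolimits_{k\ge1}2^{k(s-d)}G_k,\qquad p-1\le1,\qquad(s-d)(p-1)\le-(2-\a)p.
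\]
So (\ref{pot}) follows from Lemma \ref{abp}.

For a sufficiently large constant $C'$, the restriction $\gamma$ of $G$ to $\{U\le C'\}$ hence has mass at least $c$, and its $s$-energy is at most $C'G(\R^d)$. By (S$_s$), the measure $m':=\int\ve_y*(|z|^2\mu_y^{1/2})\,\gamma(dy)$ satisfies $m'\le m$, $m'(\R^d)\ge c$ and $\|m'\|_2\le C$. The same holds for all rescaled processes, and Proposition \ref{crit} completes the proof.
\end{proof}

\section{An energy estimate using Newtonian potentials}\label{newton}

Let $d\ge3$ and let $\sigma_{x,\rho}$ be the uniform distribution on the sphere with center $x$ and radius $\rho$. We use the $L^2$-method familiar from the study of unions of spheres (see \cite{Mi}). The additional difficulty is that, under (E), the relevant jumps may be spread over arbitrarily many scales.

We need two simple facts. Let $\check m$ denote the reflection of a finite measure $m$. Mollification shows that
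\begin{equation}\label{auto}
\|m\|_2^2\le M,\qquad\mbox{if $m*\check m$ has a density bounded by $M$.}
\end{equation}
Moreover, for $\rho'\le\rho$, the density $k_{\rho,\rho'}(t)$ of $\sigma_{0,\rho}*\sigma_{0,\rho'}$ at distance $t$ from $0$ satisfies
\begin{equation}\label{two}
k_{\rho,\rho'}(t)\le\frac C{\rho^{d-2}\rho'\,t}\,1_{\{|t-\rho|\le\rho'\}}.
\end{equation}
Indeed, $t^2=\rho^2+\rho'^2+2\rho\rho'\cos\phi$, where $\cos\phi$ has density $c\sin^{d-3}\phi$. So $k_{\rho,\rho'}(t)=c\,(\sin\phi)^{d-3}/(\rho\rho't^{d-2})$ on its support, and $\rho\sin\phi\le t$.

\begin{proof}[Proof of Theorem \ref{iso}]
1) We define a measure $\pi$ on pairs $(y,\rho)$ of centers and radii by
\[
\int f\,d\pi:=\E^0\int_0^\tau1_{\{|X_t|\ge1/16\}}\int_{|z|\le1/2}|z|^2f(X_t,|z|)\,\nu_{X_t}(dz)\,dt.
\]
By rotation invariance, $\int\sigma_{y,\rho}\,d\pi\le m$. By (\ref{time}), the mass of $\pi$ is at most $C$. It is also at least $c$. Indeed, let $|y_0|=1/8$. By Lemma \ref{steer}, with probability at least $c$ the process enters $\ov B(y_0,1/32)$ before leaving $B(y_0,1/4)$. It remains to apply the lower bound in (\ref{time}) to the ball of radius $1/32$ about the point of entry, and to note that $h_y(1/32)\le C\int_{|z|\le1/2}|z|^2\,d\nu_y$.

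2) Let
\[
\Phi(w):=\int\rho^{-2}|y-w|^{2-d}1_{\{|y-w|<\rho/2\}}\,d\pi,\qquad
\Psi(w):=\int\rho^{-d}1_{\{|y-w|<2\rho\}}\,d\pi.
\]
The function $N:=|\cdot-w|^{2-d}$ satisfies $N(y)-\int N\,d\sigma_{y,\rho}=(|y-w|^{2-d}-\rho^{2-d})^+$. Applying the Dynkin formula to radial mollifications of $N$ and using Fatou's lemma, we get
\[
\int\rho^{-2}(|y-w|^{2-d}-\rho^{2-d})^+\,d\pi\le|w|^{2-d},
\]
hence $\Phi(w)\le2|w|^{2-d}$. For $|w|\le1/32$, the integrand defining $\Phi(w)$ is bounded, since $|y|\ge1/16$. So $\Phi\le C1_{B(0,1)}$. If $f\ge0$ has Hardy--Littlewood maximal function $f^*$, then $\rho^{-d}\int_{B(y,2\rho)}f\le Cf^*$ on $B(y,\rho/2)$. Therefore $\int\Psi f\le C\int\Phi f^*\le C\|f\|_2$, that is, $\|\Psi\|_2\le C$.

3) For $\rho'\le\rho$ and $t=|x-y|$,
\begin{equation}\label{split}
k_{\rho,\rho'}(t)\le C\rho'^{-2}t^{2-d}1_{\{t<\rho'/2\}}+C\rho'^{-d}\sigma_{x,\rho}(B(y,2\rho')).
\end{equation}
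If $t<\rho'/2$, this follows from (\ref{two}) because $d\ge3$. If $t\ge\rho'/2$ and $|t-\rho|\le\rho'$, then $t\ge\rho/3$ and $\sigma_{x,\rho}(B(y,2\rho'))\ge c(\rho'/\rho)^{d-1}$, so it again follows from (\ref{two}).

Let $m':=\int_{\{\rho\ge\ve\}}\sigma_{y,\rho}\,d\pi$, with $\ve>0$ so small that $m'$ has at least half the mass of $\pi$. The density of $m'*\check m'$ at $v$ is the integral of $k_{\rho,\rho'}(|x-y-v|)$ with respect to $\pi(dx,d\rho)\pi(dy,d\rho')$ over $\rho,\rho'\ge\ve$. We apply (\ref{split}) and integrate first over the smaller sphere. Since $\Phi$ is bounded and the radii are at least $\ve$, the density is bounded, so $\|m'\|_2<\infty$. The same computation and (\ref{auto}) yield
\[
\|m'\|_2^2\le C\|\Phi\|_\infty+C\sup\nolimits_v\int\Psi(w-v)\,m'(dw)\le C+C\|m'\|_2.
\]
Thus $\|m'\|_2\le C$, and Proposition \ref{crit} applies.
\end{proof}

\section{Thin kernels do not imply H\"older continuity}\label{thin}

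To prove Theorem \ref{counter}, we add to a L\'evy process symmetric jumps which, on $n$ different scales, keep it near a lattice. One jump of the L\'evy process cannot spread the resulting thin set over a large part of space, and several jumps in quick succession are too rare.

We first fix the parameters. Let $a<\min\{1,2-\a\}$ be rational with $da>\kappa$, and choose $\theta>0$ with
\[
\theta\kappa<\a<\theta da.
\]
In case (b) we arrange that $da>\a$ and $\theta\le1$. Let $q:=1/(1+\theta)$. We choose $\eta,\zeta>0$ and $\a'\in(\a,2)$ such that
\[
\a'<\theta da(1-\eta),\qquad4\zeta<\min\{2-2a,\,2-\a-a\},
\]
and put $D:=18/\eta$. Next we take a large power $b$ of $2$ with $b^a=2^p$, $p\in\mathbb N$; then a large $A\ge p$ and a small $\lambda>0$; and finally a large $n$. Constants $C$ do not depend on $b,A,\lambda,n$, whereas $C_b$ may depend on $b$. Let
\[
\de_k:=b^{-k},\qquad\ell_k:=2^p\de_k,\qquad\de:=\de_n.
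\]
Note that $\de_{k-1}$ is a multiple of $\ell_k$. Since a linear time change does not affect the assertions, it suffices to achieve $\nu_x\ge\lambda\nu$.

Let $Z=\sum_{i\ge0}Z_i$ be the symmetric pure jump L\'evy process with L\'evy measure $\lambda\nu$, where $Z_i$ corresponds to the terms in (\ref{nu}) with $\de_{i+1}<2^{-j}\le\de_i$. The jumps of $Z_i$ have size at most $\de_i$ and rate at most $C_b\lambda\de_i^{-\a}$.

For each \emph{level} $k=1,\dots,n$ we take an independent clock which runs cyclically through the states $0,1,\dots,p$. It leaves $0$ at rate $\de_k^{-\a}$ and each of the other (\emph{busy}) states at rate $A\de_k^{-\a}$. Level $k$ also has a register $R_k\in\de_k\Z^d\cap[-\ell_k/2,\ell_k/2)^d$, which is computed modulo $\ell_k\Z^d$. We define
\[
X:=Z+M_1+\dots+M_n
\]
by the following rules. At a transition $0\to1$ of clock $k$, called a \emph{reading}, $R_k$ is set equal to $\de_k\lfloor X/\de_k\rfloor$. At each of the next $p$ transitions, $M_k$ jumps by $\pm R_k$, with a fair sign, and this jump is also added to $R_k$. Thus $R_k$ is either doubled or annihilated, and it vanishes after these $p$ steps. We start with $X_0=0$ and all clocks in state $0$.

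The whole system is a strong Markov process. The $M_k$ and $Z_i$ are orthogonal martingales. Let $N_k:=\sum_{i>k}(M_i+Z_i)$, where $M_i:=0$ for $i>n$. For $i<k$, the values of $M_i$ lie in $\ell_k\Z^d$. So, if clock $k$ is not busy at time $t$ and $u$ is its last reading (with $u=0$ if there is none), then
\begin{equation}\label{lattice}
\operatorname{dist}\Bigl(X_t-\sum\nolimits_{i\le k}(Z_i(t)-Z_i(u)),\,\ell_k\Z^d\Bigr)\le\sqrt d\,\de_k+|N_k(t)-N_k(u)|.
\end{equation}

The next lemma says that the finer levels hardly disturb level $k$. This is where $a<2-\a$ is used.

\begin{lemma}\label{noise}
Let $t_k:=b^\zeta\de_k^\a$. From every initial state of the system,
\[
\P\bigl[\sup\nolimits_{u\le t_k}|N_k(u)|>j\de_k/2\bigr]\le b^{-Dj},\qquad j\ge1,\ 1\le k\le n.
\]
\end{lemma}

\begin{proof}
Let $v_k$ be the supremum of $\de_k^{-2}\E|N_k(\de_k^\a)|^2$ over all initial states. Splitting the quadratic variation into blocks of length $\de_k^\a$, we have
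\begin{equation}\label{blocks}
\E|N_k(S)|^2\le v_k\de_k^2(1+\de_k^{-\a}\E S)
\end{equation}
for integrable stopping times $S$. We claim that $v_k\le b^{-4\zeta}$. This holds for $k=n$, since $v_n\le C\lambda$. Assume that it holds for some $k\ge 2$.

If a reading of clock $k$ gives the value $R$, then the $(i+1)$st subsequent jump of $M_k$ is nonzero with probability at most $2^{-i}$, and has size at most $\min\{2^i|R|,\sqrt d\,\ell_k\}$. So these $p$ jumps have expected quadratic variation at most $C\ell_k|R|$. The time between two readings has mean at most $2\de_k^\a$. By (\ref{lattice}) and (\ref{blocks}), given the past up to one reading, the next one satisfies
\[
\E|R|\le C\de_k+C_b\lambda\ell_k\le C\de_k;
\]
the second term accounts for jumps of $Z_0,\dots,Z_k$. The expected number of readings up to time $\de_{k-1}^\a$ is at most $b^\a$. The jumps before the second reading contribute at most $C\ell_k^2$. Adding the contributions of $Z_k$ and $N_k$, we obtain
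\[
v_{k-1}\de_{k-1}^2\le C\ell_k^2+Cb^\a\ell_k\de_k+C_b\lambda\de_k^2+(1+b^\a)\de_k^2.
\]
Hence $v_{k-1}\le C(b^{2a-2}+b^{\a+a-2})\le b^{-4\zeta}$, which proves the claim.

By (\ref{blocks}) and Doob's inequality, $|N_k|$ reaches $b^{-\zeta}\de_k$ by time $t_k$ with probability at most $2b^{-\zeta}\le1/2$. Its jumps are at most $\sqrt d\,\ell_{k+1}\le b^{-\zeta}\de_k$. By the strong Markov property, the probability in question is at most $2^{-\lfloor jb^\zeta/4\rfloor}\le b^{-Dj}$.
\end{proof}

Let us fix $t>0$ and extend all processes by $0$ to negative times. We put $W_k:=(t-t_k,t]$, $I_k:=W_k\setminus W_{k+1}$ for $k<n$, and $I_n:=W_n$. Level $j$ is called \emph{good} if clock $j$ is not busy at time $t$, the time $u$ in (\ref{lattice}) lies in $W_j$, and $|N_j(t)-N_j(u)|\le4\de_j$. Otherwise it is \emph{bad}.

\begin{lemma}\label{bad}
The probability that more than $\eta n$ levels are bad is at most $3\de^2$.
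\end{lemma}

\begin{proof}
Let $V_k$ be the oscillation of $N_k$ on $\ov I_k$. By Lemma \ref{noise}, $V_k>j\de_k$ has conditional probability at most $b^{-Dj}$ given $V_1,\dots,V_{k-1}$.

For $k<n$, let $H_k$ be the number of readings of clock $k+1$ and jumps of $Z_{k+1}$ in $W_{k+1}$. The variation of $M_{k+1}+Z_{k+1}$ on $W_{k+1}$ is at most $V_k':=\sqrt d\,\ell_{k+1}p(1+H_k)$. We put $V_n':=0$. The $H_k$ are independent and dominated by Poisson variables with mean $2b^\zeta$. Since $1-a>2\zeta$,
\[
\P[V_k'>j\de_k]\le\P[H_k\ge jb^{2\zeta}]\le b^{-Dj}.
\]

Let $r_k$ be the number of $i\le k$ with $V_k>2^{i-k}\de_i$, and define $r_k'$ in the same way from $V_k'$. If $r_k\ge j\ge1$, then $V_k>(b/2)^{j-1}\de_k\ge j\de_k$, and similarly for $r_k'$. Let $r_k''$ be the indicator of the event that clock $k$ is busy at time $t$ or $u\notin W_k$. A clock is busy at a given time with probability at most $p/A$. So these independent events have probability at most $2p/A+\exp(-b^\zeta)\le b^{-D}$.

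It follows that $\E\,b^{(D/2)\sum r_k}\le2^n$, hence $\P[\sum r_k>\eta n/3]\le2^n\de^{D\eta/6}\le\de^2$, and likewise for $r_k'$ and $r_k''$. Finally, $N_j=N_k+\sum_{j<i\le k}(M_i+Z_i)$ for $k\ge j$. Using this on each $I_k$, we see that the oscillation of $N_j$ on $W_j$ is at most $\sum_{k\ge j}(V_k+V_k')$. So at most $\sum(r_k+r_k'+r_k'')$ levels are bad.
\end{proof}

Let $G:=\int_0^\infty e^{-t}\,\P[X_t\in\cdot\,]\,dt$. We divide the torus $\R^d/\Z^d$ into half-open cubes of side $\de$. Let $g$ be the function which, on each such cube $Q$, equals $\de^{-d}G(Q+\Z^d)$.

\begin{proposition}\label{small}
For all large $n$, $\int g^q\le\de^{q\a'}$.
\end{proposition}

\begin{proof}
For fixed $t$, let $J$ be the set of bad levels. For $0\le i\le k$, $1\le k\le n$, let $K_{ik}$ be the number of jumps of $Z_i$ in $I_k$. The $K_{ik}$ are independent Poisson variables. So a given array $K=(K_{ik})$ occurs with probability at most
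\[
P_K:=\prod\nolimits_{i,k}\bigl(C_b\lambda\,b^{-\a(k-i)}\bigr)^{K_{ik}}.
\]
We claim that, given $K$ and $J$ with $\#J\le\eta n$, the point $X_t$ lies modulo $\Z^d$ in a union $S_{K,J}$ of cubes which does not depend on $t$ and satisfies
\begin{equation}\label{cover}
|S_{K,J}|\le C^n\de^{da(1-\eta)}\prod\nolimits_{i,k}\bigl(C_b(Cb^\kappa)^{k-i}\bigr)^{K_{ik}}.
\end{equation}

Indeed, a jump of $Z_i$ in $I_k$ is within $\de_k$ of one of $C_bb^{\kappa(k-i)}$ fixed points. It can appear in (\ref{lattice}) only for levels $j$ with $i\le j\le k$, so there are at most $2^{k-i+1}$ possibilities for the set of levels where it does. Let us fix these choices for all jumps, and put $L_j:=\sum_{i\le j\le k}K_{ik}$. By (\ref{lattice}), for every $j\notin J$ the point $X_t$ is within $(\sqrt d+4+L_j)\de_j$ of a fixed translate of $\ell_j\Z^d$. In each grid cube of side $\de_{j-1}$, the proportion of subcubes of side $\de_j$ which contain such points is at most $C(1+L_j)^db^{-da}\le C2^{dL_j}b^{-da}$. We multiply these proportions, use $\sum L_j\le\sum(k-i+1)K_{ik}$, and sum over the choices. This gives (\ref{cover}).

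We split $G$ according to the values of $K$ and $J$, with one further part for $\#J>\eta n$. By H\"older's inequality, a function $f\ge0$ with integral at most $P$ which vanishes outside $S$ satisfies $\int f^q\le(P|S|^\theta)^q$. Since $q<1$, Lemma \ref{bad} and (\ref{cover}) yield
\[
\int g^q\le(3\de^2)^q+C^n\de^{q\theta da(1-\eta)}\prod_{i,k}\sum_{j\ge0}\bigl(C_b\lambda\,(Cb^{\theta\kappa-\a})^{k-i}\bigr)^{qj}.
\]
For large $b$ and small $\lambda$, the ratio of the geometric series is at most $2^{-(k-i)-1}$. So the product is at most $C^n$. Since $C$ does not depend on $b$ and $\a'<\min\{2,\theta da(1-\eta)\}$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
From now on, constants may depend on everything except $n$ and $\ve$.

1) We remove the clocks by a Markovian projection (an idea from \cite{Gy}). At time $t$, the jump intensity of $M_k$ is $\frac12A\de_k^{-\a}(\ve_{R_k}+\ve_{-R_k})$ if clock $k$ is busy and $R_k\neq0$, and is zero otherwise. Let $j_x$ be the conditional mean of the sum of these intensities, with respect to $e^{-t}dt\,d\P$, given $X_t=x$. Then $j_x$ is a sum of $n$ symmetric measures, the $k$th having mass at most $A\de_k^{-\a}$ and support in $\ov B(0,\sqrt d\,\ell_k)$.

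For any kernel $(j_x)$ of this form, $\lambda\nu+j_x$ satisfies (A$_\a$) with $\Lambda$ independent of $n$. Let $\Gamma:=\sum_kA\de_k^{-\a}$ and $\Pi(x,\cdot):=\Gamma^{-1}\ve_x*j_x+(1-\Gamma^{-1}j_x(\R^d))\ve_x$. A process $Y$ with kernel $\lambda\nu+j_x$ is obtained by running $Z$ and moving according to $\Pi$ at the times of an independent Poisson process with rate $\Gamma$. We start $Y$ at $0$.

Let $\mathcal R$ be the $(1+\Gamma)$-resolvent of $Z$. The Dynkin formula for $e^{-t}\mathcal Rf(X_t)$, $f\in\mathcal C_b^2$, shows that $G=\ve_0\mathcal R+\Gamma G\Pi\mathcal R$. The measure $\int_0^\infty e^{-t}\P[Y_t\in\cdot\,]\,dt$ solves the same equation. It is therefore equal to $G$, because $\Gamma\Pi\mathcal R$ has norm $\Gamma/(1+\Gamma)<1$.

2) Let $g^*$ be the sum of the $3^d$ translates of $g$ by $\de\{-1,0,1\}^d$, so that $\int(g^*)^q\le3^d\de^{q\a'}$. Let $\Omega$ be a union of cubes, viewed also as a periodic subset of $\R^d$, and let $T$ be the entry time of $Y$ into the open $\de/2$-neighborhood of $\Omega$. By Lemma \ref{exit}, with conditional probability at least $1/2$ the process stays in $B(Y_T,\de/2)$ for a time $c\de^\a$ after $T$. So $\E e^{-T}\le C\de^{-\a}\int_\Omega g^*$. Since $\E\tau_{B(0,1)}\le C$, we get, for every $t>0$,
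\begin{equation}\label{hit}
\P[T\le\tau_{B(0,1)}]\le C/t+Ce^t\de^{-\a}\int_\Omega g^*.
\end{equation}
For $\Omega:=\{g^*\le\de^{(\a+\a')/2}\}$, both $\de^{-\a}\int_\Omega g^*$ and, by Chebyshev's inequality, the measure of the complement of $\Omega$ tend to $0$ as $n\to\infty$. This proves (a).

3) In case (b) we have $q\ge1/2$. So the average over $y\in\de\Z^d/\Z^d$ of $\int\min\{g^*,g^*(\cdot-y)\}$ is at most $(\int\sqrt{g^*})^2\le C\de^{\a'}$. Hence, for $\de<\ve<1/2$, there is $y\in\de\Z^d\cap B(0,\ve)$ such that $\Omega:=\{g^*>g^*(\cdot-y)\}$ satisfies
\[
\int_{\Omega^c}g^*+\int_\Omega g^*(\cdot-y)\le C\ve^{-d}\de^{\a'}.
\]
Let $X'$ be the process constructed as in 1) from the kernel which equals $j_x$ on $\Omega$ and $j_{x-y}$ on $\Omega^c$. Started at $0$, it can be coupled to agree with $Y$ until $Y$ enters the $\de/2$-neighborhood of $\Omega^c$. Started at $y$, it agrees with $Y+y$ until $Y+y$ enters the $\de/2$-neighborhood of $\Omega$. The function $u(x):=\P^x[X'_{\tau_{B(0,1)}}\in\Omega]$ is harmonic on $B(0,1)$. By (\ref{hit}), $u(0)\to1$ and $u(y)\to0$ as $n\to\infty$.
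\end{proof}

\section{Examples}\label{examples}

In the first three examples we assume (A$_\a$), and $\Lambda$ may have to be enlarged.

1. Suppose that $\nu_x(dz)\ge cr^{-d-\a}dz$ on a subset of $B(0,r)$ which has measure at least $cr^d$ and may depend on $x$. Taking for $\mu_x^r$ the minimum of $r^\a\nu_x$ and $cr^{-d}1_{B(0,r)}dz$, we obtain (S$_0$). This is the lower bound of Schwab and Silvestre \cite{SS}, which includes those of \cite{BL,CS}.

2. Let $0<\kappa<d$ and $\nu_x\ge c\nu$, where $\nu$ is given by (\ref{nu}) and $|\hat\mu(\xi)|\le C|\xi|^{-\kappa/2}$. By Plancherel's theorem,
\[
\|\gamma*\mu\|_2^2\le C\int|\hat\gamma(\xi)|^2|\xi|^{-\kappa}\,d\xi=C'\iint|y-y'|^{\kappa-d}\,\gamma(dy)\gamma(dy').
\]
Taking $\mu_x^r:=c\mu(2^j\cdot)$ with $r/2<2^{-j}\le r$, we obtain (S$_{d-\kappa}$). So Theorem \ref{main} applies if $\kappa\ge d(2-\a)$.

3. Let $d\ge3$ and $\nu_x\ge\nu_x'$, where $(\nu_x')$ is rotation invariant and satisfies (A$_\a$). This includes all kernels of the form $a(x,\rho,\vartheta)\,d\vartheta\,n_x(d\rho)$ in polar coordinates, with $1\le a\le\Lambda$; the radial parts $n_x$ may be atomic and mutually singular. Let $\mu_x^r$ be the restriction of $r^\a\nu_x'$ to $\{cr\le|z|\le r\}$, with $c$ small. By (\ref{auto}) and (\ref{two}), the left side in (S$_1$) is at most $C\sup_v\iint r|y-y'-v|^{-1}\gamma(dy)\gamma(dy')$. Since the Riesz kernel is positive definite, the supremum is attained at $v=0$. So (S$_1$) holds.

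4. For rotation invariant kernels, (E) is equivalent to a uniform lower scaling $h_x(r)\le C(\rho/r)^{\beta}h_x(\rho)$, $\rho\le r\le1$, with some $\beta>0$. One direction is in the proof of Lemma \ref{exit}. The other follows from $h_x(\rho)-h_x(r)\le\rho^{-2}\int_{|z|\le r}|z|^2\,d\nu_x$. So Theorem \ref{iso} allows the order to vary measurably with both the state and the scale, and to come arbitrarily close to $2$.

\begin{proof}[Proof of Corollary \ref{sharp}]
Sufficiency follows from Theorem \ref{main} and Example 3.

(1) If $s>d(\a-1)^+$, we choose $(d-s)^+<\kappa<\kappa'<\kappa_\a$. Consider the image of a self-similar Cantor measure of dimension $H\kappa'<1$ under $d$-dimensional fractional Brownian motion with a small index $H$. Almost surely its Fourier transform is $O(|\xi|^{-\kappa/2})$ (Kahane \cite[Chapter 18]{Ka}). Its support has upper Minkowski dimension at most $\kappa'$, by the H\"older continuity of the paths. After translation, symmetrization and dilation we obtain a measure $\mu$ to which both Example 2 and Theorem \ref{counter} apply. Finally, (S$_{d-\kappa}$) implies (S$_s$).

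(2) If $\a<1+1/d$, then $\a<d-1<\kappa_\a$. So Theorem \ref{counter}(b) applies to $\mu=\sigma_{0,1}$.
\end{proof}

For singular kernels, H\"older estimates were obtained in \cite{BC} for systems driven by independent stable processes with continuous coefficients, and in \cite{FR2} for kernels with small oscillation in $x$. Theorems \ref{main} and \ref{iso} need no such assumption. For harmonic functions in the sense of Section 1, the question in \cite{FR} whether (A$_\a$) alone yields a H\"older estimate has a positive answer for rotation invariant kernels in $d\ge3$, and a negative answer in general.

\begin{remark}{\rm
Theorem \ref{iso} fails for $d=1$, by Theorem \ref{counter} with $\Sigma=\{-1,1\}$ and $\a<1$. We do not know whether it holds for $d=2$. For $\a\ge2d/(d+1)$ and $s>d(\a-1)$ we have disproved (KS), but not (HC). Kernels of order zero, as in \cite{KM,H}, do not satisfy (E) and are not covered. Unlike those in \cite{CS,SS}, the constants in Theorem \ref{main} are not claimed to be uniform as $\a\to2$.}
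\end{remark}

\end{document}
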